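\documentclass[11pt]{article}
\usepackage{amsfonts,amsmath,amssymb,mathrsfs}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\al}{\alpha}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\ka}{\kappa}
\newcommand{\Ac}{\mathfrak{A}}
\newcommand{\Mc}{\mathfrak{M}}
\newcommand{\sB}{\mathscr{B}}
\newcommand{\sD}{\mathscr{D}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\cG}{{\cal G}}
\newcommand{\cO}{{\cal O}}
\newcommand{\hf}{{\frac12}}
\newcommand{\g}{{\nabla}}
\newcommand{\pd}{\partial}
\newcommand{\di}{{\rm div\,}}

\newenvironment{proof}{\trivlist\item[\hskip\labelsep{\bf Proof.}]\ignorespaces}
{\hfill$\square$\endtrivlist}

\begin{document}
\title{Squeezing in the mean and its applications to\\
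the dimension of attractors for Bingham fluids\\
and other non-smooth dissipative systems}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study dissipative equations which contain a maximal monotone, possibly
multivalued, term. The leading example is the 2D flow of a Bingham fluid.
We prove a squeezing property which uses only the energy inequality for the
difference of two solutions. It gives the Constantin--Foias--Temam trace bound
for the fractal dimension without differentiability of the evolution operator.
From it we derive (i) the finite dimensionality of the global attractor of the 2D
Bingham equations, with a bound that is linear in the Grashof number and
independent of the yield stress, (ii) a bound of Landau--Lifshitz type for the 3D
Smagorinsky model with no-slip walls, and (iii) a bound for parabolic inclusions
which depends on their linear part only.
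\end{abstract}

\section{Introduction}
We are concerned with the long time behaviour of incompressible fluids whose stress
is a non-smooth function of the rate of strain. The best known of them is the Bingham
fluid, which moves as a rigid body where the stress is below a threshold
and flows elsewhere (see \cite{DL}).
Let $\cO\subset\R^d$, $d=2,3$, be a bounded Lipschitz domain. The velocity $u$,
the pressure $P$ and the non-Newtonian part $\sigma$ of the stress satisfy
\begin{equation}\label{fl.1}
u_t+(u,\g)u-\nu\Delta u-\di\sigma+\g P=f,\quad \di u=0
\quad\mbox{in}\quad\cO\times(0,+\infty),
\end{equation}
\begin{equation}\label{fl.2}
\sigma\in\cG(Du),\qquad u|_{\pd\cO}=0,\qquad u(0)=u_0 .
\end{equation}
Here $\nu>0$, the force $f$ does not depend on time,
$Du=\hf(\g u+\g u^{T})$, and $\cG$ is a maximal monotone graph in the space of
symmetric matrices. The Bingham law with yield stress $g>0$ is
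\begin{equation}\label{bingham}
\cG(D)=\{gD/|D|\}~~\mbox{for}~D\ne0,\qquad \cG(0)=\{\sigma:\,|\sigma|\le g\}.
\end{equation}
The choice $\cG(D)=\mu|D|^{p-2}D$ gives the Ladyzhenskaya model, which for $p=3$ is
the Smagorinsky model of turbulence.

The 2D Bingham problem is globally well-posed \cite{DL}. The existence of its global
attractor goes back to Seregin \cite{Ser} and Ladyzhenskaya and Seregin \cite{LS};
see also \cite{BL}. As far as we know, it has remained open since then whether this
attractor is finite-dimensional when the force is not small.

The obstacle is common to all the usual methods. Let $w$ be the difference of two
solutions, with stresses $\sigma_1$ and $\sigma_2$.
The method of volume contraction \cite{CF,CFT,CI,Temam} gives the best bounds, but it
requires the evolution operator to be uniformly differentiable on the attractor.
Ladyzhenskaya's squeezing property \cite{Lad} needs no linearization: one
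shows that viscosity contracts the high modes $Q_Nw$. This is how Chueshov \cite{Chu}
proved finite dimensionality for the 3D primitive equations.
However, testing the equation with the high modes of $w$ calls
for an upper bound of $\sigma_1-\sigma_2$ in terms of $w$.
The method of $\ell$-trajectories \cite{MP} needs such a bound too, in order to
estimate $w_t$. For the law \eqref{bingham} there is none, since the stress is not
even determined by the velocity. What we do have is the sign
$(\sigma_1-\sigma_2):Dw\ge0$, and it is lost when $w$ is replaced by $Q_Nw$.

The same difficulty limits the known results for other equations. For power-law
fluids finite dimensionality was obtained by $\ell$-trajectories \cite{MP,BEKP},
while volume contraction has been justified in some 2D cases \cite{KP} and in 3D
after adding a regularizing term \cite{PZ}. For reaction-diffusion systems
with values in a convex set, Segatti and Zelik \cite{SZ} proved finite
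dimensionality when the set is a simplex or has a smooth boundary. For systems with
a supercritical monotone nonlinearity it is known under additional assumptions on
the derivative of the nonlinearity \cite{KSZ}.

In this paper we show that the sign is enough. Like
\cite{Lad,Chu}, we estimate differences of solutions and let
viscosity contract their high modes, but we treat many solutions at once.
To any points $x_1,\ldots,x_n$ of a Hilbert space we attach a number $I$ and
weights $\pi_{ij}\ge0$. The number $I$ is close to $\ln n$ if the points are far
apart, and it varies according to the formula
$dI=\frac14\sum\pi_{ij}\,d\|x_i-x_j\|^2$. Since the weights are nonnegative, the
monotone term can be dropped. On the other hand,
\begin{equation}\label{mean}
\hf\sum_{i,j}\pi_{ij}\|P_N(x_i-x_j)\|^2\le N
\end{equation}
for every orthoprojector $P_N$ of rank $N$. Thus the low modes carry only a bounded
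part of the mean square distance, and the rest is squeezed. This leads to
Theorem~\ref{th:sq} and to the trace bound of the volume contraction method
(Corollary~\ref{co:dim}). For the 2D Bingham fluid we obtain
\[
\dim_f\Ac\le\frac1{23}\,\frac{|\cO|\,\|f\|_{L_2}}{\nu^2}\qquad\mbox{for every}~g\ge0 .
\]
This has the same form as the classical estimate for the Navier--Stokes equations
with no-slip walls \cite{Temam,Ilyin}.

The functional $I$ is not new: it is the mutual information of a Gaussian channel.
The formula for its variation is a case of Kahane's interpolation formula
\cite{Kahane} and is closely related to the identity of Guo, Shamai and Verd\'u
\cite{GSV}. Its monotonicity under contractions is the entropic Kneser--Poulsen
theorem of Aishwarya and Li \cite{AL}, and its relation to the dimension of measures
is discussed in \cite{WV}. Inequality \eqref{mean} is the familiar fact that
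the error covariance of the best estimator does not exceed the covariance of the
noise. Our contribution is to use this error covariance in place of the projector
onto a tangent space in the trace formula.

Section~\ref{sect2} fixes the notation and collects the basic estimates for
\eqref{fl.1}, \eqref{fl.2}. The squeezing theorem and its consequences are stated in
Section~\ref{sect:res}, and the main proofs are given in Section~\ref{sect:prf}.
The Appendix recalls the proof of well-posedness.

\section{Preliminaries}\label{sect2}
Throughout the paper $V\subset H$ are real separable infinite-dimensional Hilbert
spaces, and the embedding is dense and compact. We write $\|\cdot\|$ and
$(\cdot,\cdot)$ for the norm and the inner product of $H$, and $B(z,r)$ for a closed
ball in $H$. The fractal dimension of a precompact set $X\subset H$ is
\[
\dim_fX=\limsup_{r\to0}\frac{\ln N(X,r)}{\ln(1/r)},
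\]
where $N(X,r)$ is the least number of balls of radius $r$ which cover $X$.
An exponential attractor is a compact forward invariant set of finite fractal
dimension which attracts bounded sets at an exponential rate.

For problem \eqref{fl.1}, \eqref{fl.2} the spaces $H$, $V$ and $V_p$ are the closures
of the smooth compactly supported solenoidal fields in $L_2(\cO)$, $H^1(\cO)$ and
$W^{1,p}(\cO)$. In this setting $\|\cdot\|$ denotes any $L_2$ norm, and matrices carry
the Euclidean norm. We recall that $\|\g u\|^2=2\|Du\|^2$ on $V$, and that
$\|Du\|_{L_p}$ is an equivalent norm on $V_p$ by Korn's inequality.
We denote by $\la_1$ the first eigenvalue of the Stokes operator, and we put
\[
b=1+d/2,\qquad b'=1+2/d .
\]
Our hypothesis on the constitutive law is the following.
\begin{enumerate}
\item[{\bf(G)}] The graph $\cG$ is maximal monotone and everywhere defined, and
$0\in\cG(0)$. There are $c_0,c_1>0$ and an exponent $p$, with $p\ge2$ if $d=2$ and
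$p>5/2$ if $d=3$, such that for all $\sigma\in\cG(D)$
\[
|\sigma|\le c_1(1+|D|^{p-1}),\qquad 2\nu|D|^2+\sigma:D\ge c_0|D|^p-c_1 .
\]
\end{enumerate}
For $d=2$ the law \eqref{bingham} satisfies {\bf(G)} with $p=2$.
A weak solution is a function $u\in C(\R_+;H)$ such that for every $T>0$ we have
$u\in L_p(0,T;V_p)$, $u_t\in L_{p'}(0,T;V_p')$, and \eqref{fl.1} holds in $V_p'$ with
some $\sigma\in L_{p'}(\cO\times(0,T))$ satisfying $\sigma\in\cG(Du)$ almost everywhere.
The next statement is standard (cf.\ \cite{DL,Lions,BGMS} and see the Appendix).

\begin{proposition}\label{pr:wp}
Assume {\bf(G)} and let $f\in H$. For each $u_0\in H$ problem
\eqref{fl.1}, \eqref{fl.2} has exactly one weak solution $u(t)=S_tu_0$. It satisfies
\begin{equation}\label{energy}
\hf\frac{d}{dt}\|u\|^2+\nu\|\g u\|^2+\int_\cO\sigma:Du\,dx=(f,u),
\end{equation}
and the difference $w=u-v$ of two solutions satisfies
\begin{equation}\label{dif}
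\hf\frac{d}{dt}\|w\|^2+\nu\|\g w\|^2+\int_\cO(Du\,w)\cdot w\,dx\le0 .
\end{equation}
If $\|u(0)\|,\|v(0)\|\le R$, then
\begin{equation}\label{apriori}
\int_0^T\big(\|u\|^p_{V_p}+\|u_t\|^{p'}_{V_p'}\big)dt\le C_{T,R},
\end{equation}
\begin{equation}\label{lip}
\max_{[0,T]}\|w(t)\|^2+\int_0^T\|\g w\|^2dt\le C_{T,R}\|w(0)\|^2 .
\end{equation}
\end{proposition}

We also need the Lieb--Thirring inequality and the Li--Yau bound for the Stokes
operator.
\begin{lemma}[\cite{Temam,Ilyin}]\label{le:lt}
Let solenoidal fields $\phi_1,\ldots,\phi_m\in V$ be orthonormal in $L_2(\cO)$, and let
$\rho=\sum_k|\phi_k|^2$. Then
\[
\int_\cO\rho^{b'}dx\le k_d\sum_{k=1}^m\|\g\phi_k\|^2,
\]
where $k_d$ depends only on $d$. For $d=2$ one can take $k_2=1/(2\sqrt3)$, and
moreover $\sum_k\|\g\phi_k\|^2\ge2\pi m^2/|\cO|$. In particular,
$\la_1\ge2\pi/|\cO|$ for $d=2$.
\end{lemma}

The last lemma of this section gives compactness with no information on
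time derivatives.
\begin{lemma}\label{le:comp}
Let ${\cal U}\subset C([0,1];H)$. Suppose that there is $C>0$ such that
\[
\|u(1)-v(1)\|\le C\|u(t)-v(t)\|,\qquad \int_0^1\|u-v\|_V^2\,d\tau\le C^2
\]
for all $u,v\in{\cal U}$ and $t\in[0,1]$.
Then $\{u(1):u\in{\cal U}\}$ is precompact in $H$.
\end{lemma}
\begin{proof}
Let $u_1(1),\ldots,u_n(1)$ have mutual distances at least $\delta>0$. There is a time
$t$ at which $\sum_i\|u_i(t)-u_1(t)\|_V^2\le nC^2$. At least half of the vectors
$u_i(t)-u_1(t)$ then lie in the ball of radius $2C$ in $V$, and their mutual distances
in $H$ are at least $\delta/C$. This ball is precompact in $H$, so $n$ is bounded by a
number which depends only on $\delta$ and $C$.
\end{proof}

\section{Results}\label{sect:res}
We begin with an abstract setting. Let $\sD\subset H$ be compact and let
$S_t:\sD\to\sD$ be a semigroup whose trajectories are continuous in time.
Suppose that for every $z\in\sD$ and almost every $t>0$ we are given a quadratic form
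$a_z(t;\cdot)$ on $V$, of any sign, with the following properties.
\begin{enumerate}
\item[{\bf(H1)}] For every $T>0$ there is a function $\omega_T(r)$, tending to zero as
$r\to0$, for which the following holds. If $z\in\sD$, $u,v\in\sD\cap B(z,r)$ and
$w(t)=S_tu-S_tv$, then $w(t)\in V$ for almost all $t$, the function $a_z(t;w(t))$
is integrable on $(0,T)$, and
\[
\|w(t)\|^2-\|w(s)\|^2\le\int_s^t\big[-2a_z(\tau;w(\tau))+h(\tau)\big]d\tau,
\quad0\le s\le t\le T .
\]
Here $h\ge0$ may depend on $z,u,v$, and $\int_0^Th\,d\tau\le r^2\omega_T(r)$.
\item[{\bf(H2)}] There are positive numbers $\ka,\Lambda,T_0$ and functions
$\ell_z\ge0$ such that
\[
\int_0^T\ell_z(t)\,dt\le\Lambda T\quad\mbox{for all}~z\in\sD,~T\ge T_0,
\]
and, for almost every $t$,
\[
\sum_{k=1}^m\big[\ka-a_z(t;\phi_k)\big]\le\ell_z(t)
\]
for all finite families $\phi_1,\ldots,\phi_m\in V$ which are orthonormal in $H$.
\end{enumerate}
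Condition {\bf(H2)} is the usual trace estimate. Condition {\bf(H1)} replaces
differentiability. It is one-sided, so that monotone terms can be left out of the form
$a_z$. The following theorem is the central result of the paper.

\begin{theorem}[Squeezing]\label{th:sq}
Assume {\bf(H1)} and {\bf(H2)}. For $T\ge T_0$ put
\[
n_T=\lceil12e^{\Lambda T}\rceil,\qquad q_T=\sqrt{8\ln n_T}\;e^{-\ka T}.
\]
Then there is $r_T>0$ such that
\begin{equation}\label{sq}
\min_{i\ne j}\|S_Tu_i-S_Tu_j\|\le q_T\,r
\end{equation}
whenever $0<r\le r_T$, $z\in\sD$ and $u_1,\ldots,u_{n_T}\in\sD\cap B(z,r)$.
\end{theorem}

The squeezing property of \cite{Lad,Chu} implies a statement of the form \eqref{sq},
because among sufficiently many solutions two must have nearly the same low modes.
This consequence is all that the covering argument needs.

\begin{corollary}[Trace Bound]\label{co:dim}
Assume {\bf(H1)} and {\bf(H2)}. If $\Ac\subset\sD$ and $S_t\Ac=\Ac$ for all $t\ge0$, then
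\[
\dim_f\Ac\le\Lambda/\ka .
\]
Suppose in addition that for every $T>0$
\begin{equation}\label{holder}
\|S_tu-S_sv\|\le C_T\big(\|u-v\|+|t-s|^{1/2}\big),\quad u,v\in\sD,~~s,t\in[0,T].
\end{equation}
Then $(S_t,\sD)$ has an exponential attractor of dimension at most $\Lambda/\ka+3$.
\end{corollary}
\begin{proof}
Take $T$ so large that $q=q_T<1$, and write $n=n_T$. Let $X\subset\sD\cap B(z,r)$ with
$z\in\sD$ and $r\le r_T$. By \eqref{sq} a maximal subset of $S_TX$ with mutual distances
greater than $qr$ has fewer than $n$ points. Hence $S_TX$ is covered by at most $n$ balls
of radius $qr$ with centres in $S_TX$. Starting with a cover of $\sD$ by $N_0$ balls of
radius $r_T$, we obtain by induction sets $E_k\subset S_{kT}\sD$ such that
\begin{equation}\label{cover}
\#E_k\le N_0n^k,\qquad S_{kT}\sD\subset\bigcup_{z\in E_k}B(z,q^kr_T).
\end{equation}
Since $\Ac\subset S_{kT}\sD$ for all $k$, we have $\dim_f\Ac\le d_T:=\ln n_T/\ln(1/q_T)$.
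It remains to note that $d_T\to\Lambda/\ka$ as $T\to\infty$.

For the second claim we use the construction of \cite{EFNT}. Let $\Mc_0$ be the closure
of $\bigcup_{j,k\ge0}S_{jT}E_k$. The sets with $j+k\ge m$ lie in $S_{mT}\sD$, and the
others contain at most $m^2N_0n^m$ points in total. So $\dim_f\Mc_0\le d_T$ by
\eqref{cover}. By \eqref{holder} the set $\Mc=\bigcup_{0\le t\le T}S_t\Mc_0$ is compact
and forward invariant, and $\dim_f\Mc\le d_T+2$. For $t\ge kT$ the set $S_t\sD$ lies
within distance $q^kr_T$ of $E_k\subset\Mc$. We choose $T$ with $d_T\le\Lambda/\ka+1$.
\end{proof}

We now return to the fluid equations.

\begin{theorem}[Finite Dimension]\label{th:fluid}
Assume {\bf(G)} and let $f\in H$. Then the system $(S_t,H)$ generated by
\eqref{fl.1}, \eqref{fl.2} has a compact global attractor $\Ac$ and an exponential
attractor. The mean rate of strain
\[
\gamma=\limsup_{T\to\infty}\,\sup_{z\in\Ac}
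\left[\frac1{T|\cO|}\int_0^T\!\!\int_\cO|D(S_tz)|^{b}\,dx\,dt\right]^{1/b}
\]
is finite, and with a constant $C_d$ depending only on $d$
\begin{equation}\label{dim-gen}
\dim_f\Ac\le C_d\,|\cO|\,(\gamma/\nu)^{d/2}.
\end{equation}
If $d=2$, then for every admissible graph $\cG$, and in particular for the Bingham law
\eqref{bingham} with any yield stress,
\begin{equation}\label{dim-2d}
\dim_f\Ac\le\frac{\sqrt{k_2}}{4\pi}\,G\le\frac{G}{23},\qquad
\mbox{where}\quad G=\frac{|\cO|\,\|f\|}{\nu^2}.
\end{equation}
\end{theorem}

For the 3D Navier--Stokes equations an estimate of the form \eqref{dim-gen} is known for
invariant sets which are assumed to be regular \cite{CFT}. For the Smagorinsky model it
now holds without such an assumption, and it can be expressed through the actual rate of
energy dissipation.

\begin{corollary}[Smagorinsky Model]\label{co:smag}
Let $d=3$, $f\in H$ and $\cG(D)=\delta^2|D|D$, where $\delta>0$ is the mixing length. Put
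\[
\eps=\limsup_{T\to\infty}\,\sup_{u(0)\in\Ac}\frac1{T|\cO|}\int_0^T\!\!\int_\cO
\big(2\nu|Du|^2+\delta^2|Du|^3\big)dx\,dt,
\]
and let $l_K=(\nu^3/\eps)^{1/4}$ be the Kolmogorov length. Then
\[
\dim_f\Ac\le C_3\frac{|\cO|}{\delta\,l_K^{2}}\le C(\cO)\frac{\|f\|^{3/4}}{(\delta\nu)^{3/2}} .
\]
In particular, the Landau--Lifshitz bound $\dim_f\Ac\le C_3|\cO|/l_K^3$ holds if
$\delta\ge l_K$.
\end{corollary}
\begin{proof}
Hypothesis {\bf(G)} holds with $p=3$. H\"older's inequality gives
$\gamma\le(\eps/\delta^2)^{1/3}$, and the first bound follows from \eqref{dim-gen}.
We average \eqref{energy} in time and use $\|u\|\le C(\cO)\|Du\|_{L_3}$. This yields
$\eps\le C(\cO)\|f\|(\eps/\delta^2)^{1/3}$, that is,
$\eps\le C(\cO)\|f\|^{3/2}/\delta$, which gives the second bound.
\end{proof}

\begin{remark}
{\rm
The Newtonian viscosity $\nu>0$ is essential for our argument. Hypothesis {\bf(G)} also
excludes the pure Bingham law in 3D, for which the uniqueness of weak solutions is not
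known. It does admit the sum of the Bingham law and a power law with $p>5/2$.
}
\end{remark}

Our last application concerns the inclusion
\begin{equation}\label{incl}
u_t+Au+M(u)\ni0
\end{equation}
in an abstract triple $V\subset H\subset V'$. Here $M\subset V\times V'$ is an
\emph{arbitrary} maximal monotone operator, and $A:V\to V'$ is a bounded linear operator
such that
\begin{equation}\label{garding}
\langle Aw,w\rangle\ge c\|w\|_V^2-C_A\|w\|^2,\qquad c>0 .
\end{equation}
As we recall in Section~\ref{sect:incl}, problem \eqref{incl} generates a semigroup
$S_t$ on a closed subset of $H$. Let $\al_1\le\al_2\le\ldots\to+\infty$ be the
eigenvalues of the self-adjoint operator in $H$ defined by the quadratic form
$\langle Aw,w\rangle$.

\begin{theorem}[Monotone Perturbations]\label{th:incl}
Let $n\ge0$ be the largest integer such that $\al_1+\ldots+\al_n\le0$. Then every
bounded set $\Ac\subset H$ with $S_t\Ac=\Ac$ for all $t\ge0$ is precompact, and
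\begin{equation}\label{ky}
\dim_f\Ac\le n+\frac{|\al_1+\ldots+\al_n|}{\al_{n+1}} .
\end{equation}
If $S_t$ has a bounded absorbing set, then it has a compact global attractor, and this
attractor satisfies \eqref{ky}.
\end{theorem}

Thus no monotone term can raise the dimension above the Kaplan--Yorke number of the
symmetric part of $A$. We give two examples, in which the space dimension $d$ is
arbitrary. The first is the system
\begin{equation}\label{rd}
u_t-{\sf D}\Delta u+\beta(u)\ni Ku+f,\qquad u|_{\pd\cO}=0,\qquad u(x,t)\in\R^m .
\end{equation}
Here $K>0$, $f\in[L_2(\cO)]^m$, the constant matrix ${\sf D}$ satisfies
${\sf D}y\cdot y\ge\nu|y|^2$, and $\beta$ is a maximal monotone graph in $\R^m$ with
$0\in\beta(0)$. For instance, $\beta$ may be a continuous monotone map of any growth, or
the normal cone of any closed convex set containing the origin. We write \eqref{rd} in the
form \eqref{incl} with $H=[L_2(\cO)]^m$, $V=[H^1_0(\cO)]^m$ and $A=-{\sf D}\Delta-K$. For
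$M$ we take any maximal monotone extension of
$\{(u,\chi-f):u\in V,\ \chi\in H,\ \chi\in\beta(u)~\mbox{a.e.}\}$.

\begin{corollary}[Reaction-Diffusion Systems]\label{co:rd}
Every bounded invariant set of \eqref{rd} satisfies
\[
\dim_f\Ac\le n_*:=\Big(1+\frac2d\Big)^{d/2}\,\frac{m\,v_d\,|\cO|}{(2\pi)^d}
\Big(\frac K\nu\Big)^{d/2},
\]
where $v_d$ is the volume of the unit ball in $\R^d$.
\end{corollary}
\begin{proof}
Let $\mu_j$ be the eigenvalues of $-\Delta$ in $[H^1_0(\cO)]^m$. The Li--Yau inequality
\cite{LY}, applied to $m$ disjoint copies of $\cO$, states that
\[
\mu_1+\ldots+\mu_k\ge\frac{4\pi^2d}{d+2}\,(m\,v_d|\cO|)^{-2/d}\,k^{1+2/d}.
\]
Since $\al_j\ge\nu\mu_j-K$, we get $\al_1+\ldots+\al_k\ge Kk\,[(k/n_*)^{2/d}-1]$.
The right-hand side is convex in $k\in\R_+$ and positive for $k>n_*$. So the piecewise
linear interpolant of the left-hand side is also positive for $k>n_*$. The bound in
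\eqref{ky} is a zero of this interpolant.
\end{proof}

\begin{remark}
{\rm
This bound is asymptotically sharp up to the factor $(1+2/d)^{d/2}<e$. Indeed, let
${\sf D}=\nu\,{\rm Id}$, $f=0$, and let $\beta$ be the normal cone of a bounded convex
neighbourhood of the origin. Then the attractor contains a ball in the span of the
eigenfunctions with $\nu\mu_j<K$, and Weyl's law gives the claim as $K/\nu\to\infty$.
}
\end{remark}

The second example is the Cahn--Hilliard equation
\begin{equation}\label{ch}
u_t=\Delta\mu,\qquad\mu\in-\nu\Delta u-Ku+\pd\psi(u),
\end{equation}
with Neumann conditions for $u$ and $\mu$ and with a prescribed mean value $\bar u$. The
function $\psi:\R\to[0,+\infty]$ is convex, lower semicontinuous, finite near $\bar u$
and infinite outside $[-1,1]$. We use the variational formulation, which is \eqref{incl}
for $v=u-\bar u$ with the following data. The space $V$ consists of the $H^1$ functions
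with zero mean, $H$ is its completion in the norm $\|(-\Delta)^{-1/2}v\|_{L_2}$,
\[
\langle Av,w\rangle=\int_\cO(\nu\g v\cdot\g w-Kvw)\,dx,
\]
and $M$ is the subdifferential on $V$ of $\int_\cO\psi(\bar u+v)\,dx$. The phase space is
bounded in $H$ because $|u|\le1$. Theorem~\ref{th:incl} therefore gives the following.

\begin{corollary}[Cahn--Hilliard Equation]\label{co:ch}
Problem \eqref{ch} has a global attractor in $H$. It satisfies \eqref{ky} with
$\al_j=\mu_j(\nu\mu_j-K)$ arranged in increasing order, where $\mu_j$ are the positive
Neumann eigenvalues of $-\Delta$. This bound does not depend on $\psi$.
\end{corollary}

For logarithmic potentials finite dimensionality was proved in \cite{MZ}.
Corollary~\ref{co:ch} also covers the double obstacle potential of \cite{BE}, for which we
know of no earlier proof.

\section{Proofs}\label{sect:prf}

\subsection{A functional of finite configurations}
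Let $x=(x_1,\ldots,x_n)\in H^n$, and let $Z$ be a standard Gaussian vector in a
finite-dimensional subspace which contains all the $x_i$. We put
\[
L_i=\exp\Big\{(Z,x_i)-\hf\|x_i\|^2\Big\},\qquad L=\frac1n\sum_{i=1}^nL_i,
\]
\begin{equation}\label{def-I}
I(x)=\frac1{2n}\sum_{i=1}^n\|x_i\|^2-\E[L\ln L],\qquad
\pi_{ij}(x)=\frac1{n^2}\,\E\frac{L_iL_j}{L}.
\end{equation}
We shall use the shift formula
\begin{equation}\label{shift}
\E[L_iF(Z)]=\E F(Z+x_i).
\end{equation}
It gives $\E L_i=1$, and hence
\begin{equation}\label{marg}
\pi_{ij}=\pi_{ji}\ge0,\qquad\sum_{j=1}^n\pi_{ij}=\frac1n .
\end{equation}
The Gaussian vector $((Z,x_i))_{i\le n}$ has the covariance matrix
$\Sigma(x)=((x_i,x_j))_{i,j\le n}$. So $I$ and $\pi_{ij}$ depend only on $\Sigma(x)$, and
we may regard them as functions on the cone of nonnegative definite matrices. The
functions $\pi_{ij}$ are continuous on this cone. To see this, realize the Gaussian vector
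as $\Sigma^{1/2}$ times a standard one, and use $L_iL_j/L\le nL_j$ and dominated
convergence.

\begin{lemma}\label{le:size}
If $\|x_i\|\le1$ for all $i$, then $I(x)\le1/2$. If $\|x_i-x_j\|^2\ge8\ln n$ for all
$i\ne j$, then $I(x)\ge\ln(n/4)$.
\end{lemma}
\begin{proof}
Since $\E L=1$, Jensen's inequality gives $\E[L\ln L]\ge0$, and the first claim follows.
By \eqref{shift} we have $\E[L_i\ln L_i]=\hf\|x_i\|^2$. Using \eqref{shift} once more,
we find
\[
I(x)=\frac1n\sum_i\E\Big[L_i\ln\frac{L_i}L\Big]
=\ln n-\frac1n\sum_i\E\ln\Big(1+\sum_{j\ne i}Y_{ij}\Big),
\]
where $Y_{ij}=\exp\{(Z,x_j-x_i)-\hf\|x_j-x_i\|^2\}$. Under the second assumption
$\E Y_{ij}^{1/2}=\exp\{-\|x_i-x_j\|^2/8\}\le1/n$. Therefore, by Jensen's inequality,
\[
\E\ln\Big(1+\sum_{j\ne i}Y_{ij}\Big)\le2\,\E\ln\Big(1+\sum_{j\ne i}Y_{ij}^{1/2}\Big)\le2\ln2,
\]
which proves the second claim.
\end{proof}

\begin{lemma}\label{le:var}
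Let $x:[0,T]\to H^n$ be continuous. Suppose that for some $\psi_{ij}\in L_1(0,T)$ and all
$0\le s\le t\le T$
\[
\|x_i(t)-x_j(t)\|^2-\|x_i(s)-x_j(s)\|^2\le\int_s^t\psi_{ij}\,d\tau .
\]
Then
\[
I(x(T))-I(x(0))\le\frac14\sum_{i,j}\int_0^T\pi_{ij}(x(t))\,\psi_{ij}(t)\,dt .
\]
\end{lemma}
\begin{proof}
We first compare two configurations $x,y\in H^n$. Let $\xi$ and $\eta$ be independent
centred Gaussian vectors with covariances $\Sigma(x)$ and $\Sigma(y)$. For
$0\le\theta\le1$ the vector $\zeta=\sqrt{1-\theta}\,\xi+\sqrt\theta\,\eta$ has the
covariance
\[
\Sigma^\theta=\Sigma(x)+\theta\Sigma',\qquad\Sigma'=\Sigma(y)-\Sigma(x).
\]
We compute $I(\Sigma^\theta)$ with $L_i=\exp\{\zeta_i-\hf\Sigma^\theta_{ii}\}$. It is
continuous in $\theta\in[0,1]$. For $0<\theta<1$ put $\dot\zeta=d\zeta/d\theta$; then
$\E\dot\zeta_i\zeta_j=\hf\Sigma'_{ij}$. All the functions below grow at most exponentially
in $(\xi,\eta)$, so we may differentiate under the expectation and integrate by parts.
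We have
\[
\frac{d}{d\theta}\E[L\ln L]=\frac1n\sum_i
\E\Big[(1+\ln L)L_i\Big(\dot\zeta_i-\hf\Sigma'_{ii}\Big)\Big],
\]
and Gaussian integration by parts gives
\[
\E\big[\dot\zeta_i(1+\ln L)L_i\big]=\hf\Sigma'_{ii}\,\E\big[(1+\ln L)L_i\big]
+\frac1{2n}\sum_j\Sigma'_{ij}\,\E\frac{L_iL_j}L .
\]
Thus $\frac{d}{d\theta}\E[L\ln L]=\hf\sum_{i,j}\pi_{ij}(\Sigma^\theta)\Sigma'_{ij}$.
In view of \eqref{marg},
\[
\frac{d}{d\theta}I(\Sigma^\theta)=\frac14\sum_{i,j}\pi_{ij}(\Sigma^\theta)
\big(\Sigma'_{ii}+\Sigma'_{jj}-2\Sigma'_{ij}\big).
\]
Integration in $\theta$ yields
\begin{equation}\label{interp}
I(y)-I(x)=\frac14\sum_{i,j}\big(\|y_i-y_j\|^2-\|x_i-x_j\|^2\big)
\int_0^1\pi_{ij}(\Sigma^\theta)\,d\theta .
\end{equation}

Now take a partition $0=t_0<\ldots<t_N=T$, apply \eqref{interp} to each pair
$x(t_k),x(t_{k+1})$ and sum over $k$. The weights are nonnegative, so we obtain
\[
I(x(T))-I(x(0))\le\frac14\sum_{i,j}\int_0^T\bar\pi_{ij}(t)\psi_{ij}(t)\,dt,
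\]
where $\bar\pi_{ij}$ equals on $[t_k,t_{k+1})$ the corresponding integral over $\theta$ in
\eqref{interp}. The matrix $\Sigma(x(t))$ is continuous in $t$, and $\pi_{ij}$ is uniformly
continuous on bounded sets of matrices. Hence $\bar\pi_{ij}(t)\to\pi_{ij}(x(t))$ uniformly
as the mesh of the partition tends to zero.
\end{proof}

The next lemma contains \eqref{mean} as the case $Q(\phi)=\|P_N\phi\|^2$.

\begin{lemma}\label{le:mean}
Let $x\in H^n$ and let $Q$ be a quadratic form on the space
$E={\rm Span}\{x_i-x_j\}$. Then there is an orthonormal, possibly empty, family
$\phi_1,\ldots,\phi_m$ in $E$ such that
\[
\hf\sum_{i,j}\pi_{ij}(x)\,Q(x_i-x_j)\le\sum_{k=1}^mQ(\phi_k).
\]
\end{lemma}
\begin{proof}
Define a nonnegative symmetric operator on $E$ by
\[
\Gamma e=\hf\sum_{i,j}\pi_{ij}\,(x_i-x_j,e)\,(x_i-x_j).
\]
We claim that $\Gamma\le{\rm Id}$. The random numbers $p_i=L_i/(nL)$ are positive, their
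sum is one, and $\pi_{ij}=\E[Lp_ip_j]$. For any real numbers $s_1,\ldots,s_n$ and $s$ we have
\[
\hf\sum_{i,j}p_ip_j(s_i-s_j)^2\le\sum_ip_i(s_i-s)^2,
\]
because the left-hand side is a variance. We take $s_i=(x_i,e)$ and $s=(Z,e)$, multiply by
$L$ and take the expectation. By \eqref{shift},
\[
(\Gamma e,e)\le\frac1n\sum_i\E\big[L_i\,(Z-x_i,e)^2\big]=\E(Z,e)^2=\|e\|^2 .
\]
So $E$ has an orthonormal basis $\{e_k\}$ with $\Gamma e_k=\gamma_ke_k$ and
$0\le\gamma_k\le1$. Let $\widehat Q$ be the symmetric operator on $E$ which represents $Q$.
Then
\[
\hf\sum_{i,j}\pi_{ij}Q(x_i-x_j)={\rm Tr}\,(\widehat Q\Gamma)=\sum_k\gamma_kQ(e_k).
\]
We take for $\phi_1,\ldots,\phi_m$ those $e_k$ for which $Q(e_k)>0$.
\end{proof}

\subsection{Proof of Theorem~\ref{th:sq}}
Fix $T\ge T_0$ and write $n=n_T$. Choose $r_T>0$ such that
\begin{equation}\label{rT}
n\,e^{2\ka T}\omega_T(r)\le2\quad\mbox{for}~0<r\le r_T .
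\end{equation}
Given $r\le r_T$, $z\in\sD$ and $u_1,\ldots,u_n\in\sD\cap B(z,r)$, we consider the
magnified configuration
\[
x_i(t)=\frac{e^{\ka t}}r\,(S_tu_i-S_tz),\qquad i=1,\ldots,n .
\]
Let $h_{ij}$ be the function which {\bf(H1)} assigns to $z,u_i,u_j$. By {\bf(H1)} the
continuous function $\|S_tu_i-S_tu_j\|^2$ is the sum of an absolutely continuous function
and a nonincreasing one. So we can apply the product rule to it. We find that the hypothesis
of Lemma~\ref{le:var} holds with
\[
\psi_{ij}(t)=2Q_t\big(x_i(t)-x_j(t)\big)+r^{-2}e^{2\ka t}h_{ij}(t),\qquad
Q_t(\phi)=\ka\|\phi\|^2-a_z(t;\phi).
\]
For almost every $t$ all the differences $x_i(t)-x_j(t)$ belong to $V$. Hence
Lemma~\ref{le:mean} and {\bf(H2)} give
\[
\hf\sum_{i,j}\pi_{ij}(x(t))\,Q_t\big(x_i(t)-x_j(t)\big)\le\ell_z(t)
\quad\mbox{for almost all}~t .
\]
By \eqref{marg} we have $\pi_{ij}\le1/n$. Therefore Lemma~\ref{le:var} and \eqref{rT} yield
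\[
I(x(T))-I(x(0))\le\Lambda T+\frac{n}4\,e^{2\ka T}\omega_T(r)\le\Lambda T+\hf .
\]
Since $\|x_i(0)\|\le1$, the first part of Lemma~\ref{le:size} shows that
$I(x(T))\le\Lambda T+1$.

Suppose that \eqref{sq} is false. Then $\|x_i(T)-x_j(T)\|^2>8\ln n$ for all $i\ne j$, and
the second part of Lemma~\ref{le:size} gives
\[
I(x(T))\ge\ln(n/4)\ge\Lambda T+\ln3>\Lambda T+1 .
\]
This contradiction proves the theorem.

\subsection{Proof of Theorem~\ref{th:fluid}}

\subsubsection{A compact absorbing set}
Since $0\in\cG(0)$, we have $\sigma:Du\ge0$, and \eqref{energy} implies
\begin{equation}\label{diss}
\frac{d}{dt}\|u\|^2+\nu\|\g u\|^2\le\frac{\|f\|^2}{\nu\la_1}.
\end{equation}
So the ball $\sB=B(0,1+\|f\|/(\nu\la_1))$ is forward invariant and absorbing. By
\eqref{lip} the solutions starting in $\sB$ satisfy the assumptions of
Lemma~\ref{le:comp}. Thus the closure $\sD$ of $S_1\sB$ is a compact forward invariant
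absorbing set. Consequently there is a compact global attractor $\Ac\subset\sD$
(see \cite[Chap.~I]{Temam}). We have $p\ge b$, so \eqref{apriori}, applied on successive
unit intervals, shows that
\begin{equation}\label{strain}
\sup_{T\ge1}\,\sup_{z\in\sD}\frac1T\int_0^T\!\!\int_\cO|D(S_tz)|^b\,dx\,dt<\infty .
\end{equation}
In particular, $\gamma$ is finite.

We next check \eqref{holder}. Let $u(0)\in\sB$, $0<s\le1$ and $w(t)=u(t+s)-u(t)$. By
\eqref{lip} and \eqref{apriori},
\[
\|w(1)\|^2\le C\int_0^1\|w\|^2dt\le C\|w\|_{L_{p'}(0,1;V_p')}\|w\|_{L_p(0,1;V_p)}\le Cs .
\]
Hence $\|S_sz-z\|\le Cs^{1/2}$ for $z\in S_1\sB$, and by continuity for $z\in\sD$.
Together with \eqref{lip} this gives \eqref{holder}.

\subsubsection{Verification of (H1)}
For $z\in\sD$ we write $z(t)=S_tz$. Whenever $z(t)\in V$, we define
\[
a_z(t;\phi)=\nu\|\g\phi\|^2+\int_\cO\big(Dz(t)\,\phi\big)\cdot\phi\,dx,\qquad\phi\in V .
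\]
This is the form of the linearized Navier--Stokes operator, and $\cG$ does not enter it.
Let $u(t)$ and $v(t)$ be solutions starting in $\sD\cap B(z,r)$, and let $w=u-v$. By
\eqref{dif} the inequality in {\bf(H1)} holds with
\[
h(t)=2\int_\cO|D(u(t)-z(t))|\,|w(t)|^2dx .
\]
Let $\cO_T=\cO\times(0,T)$. The Gagliardo--Nirenberg inequality
\begin{equation}\label{gn}
\int_\cO|w|^{2b'}dx\le C\|w\|^{4/d}\|\g w\|^2
\end{equation}
and \eqref{lip} give $\|w\|_{L_{2b'}(\cO_T)}\le C_Tr$. By H\"older's inequality
$a_z(t;w(t))$ is integrable, and
\[
\int_0^Th\,dt\le C_T\,r^2\,\|D(u-z)\|_{L_b(\cO_T)} .
\]
From \eqref{lip} and \eqref{apriori} we know that $\|D(u-z)\|_{L_2(\cO_T)}\le C_Tr$ and
$\|D(u-z)\|_{L_p(\cO_T)}\le C_T$. If $d=2$, then $b=2$. If $d=3$, then $2<b<p$ and we
interpolate. In both cases {\bf(H1)} holds on $\sD$, and hence on $\Ac$, with
$\omega_T(r)=C_Tr^\vartheta$ for some $\vartheta>0$.

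\subsubsection{Trace estimates}
The remaining computation is the one familiar from the Navier--Stokes equations.
Let $\phi_1,\ldots,\phi_m\in V$ be orthonormal in $H$ and let $\rho=\sum_k|\phi_k|^2$.
Lemma~\ref{le:lt} gives
\begin{align*}
\sum_{k=1}^m\big[\ka-a_z(t;\phi_k)\big]
&\le\int_\cO\Big[(\ka+|Dz(t)|)\rho-\frac\nu{k_d}\rho^{b'}\Big]dx\\
&\le\Big(\frac{k_d}\nu\Big)^{d/2}\int_\cO(\ka+|Dz(t)|)^b\,dx=:\ell_z(t).
\end{align*}
In the last step we used that the first integrand is positive only where
$\rho<[k_d(\ka+|Dz|)/\nu]^{d/2}$. By \eqref{strain}, condition {\bf(H2)} holds on $\sD$
with $\ka=1$ and some $\Lambda$. Since $\sD$ is absorbing, Corollary~\ref{co:dim} provides
an exponential attractor for $(S_t,H)$.

Now we use $\Ac$ in place of $\sD$ and take any $\ka>\gamma$. By Minkowski's inequality
{\bf(H2)} holds with $\Lambda=(k_d/\nu)^{d/2}|\cO|(2\ka)^b$ and sufficiently large $T_0$.
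Corollary~\ref{co:dim} yields $\dim_f\Ac\le2^b|\cO|(k_d\ka/\nu)^{d/2}$. Letting
$\ka\downarrow\gamma$ we obtain \eqref{dim-gen}.

Finally, let $d=2$. The matrix $Dz$ is symmetric and traceless, so its eigenvalues are
$\pm|Dz|/\sqrt2$. Put $W=\sum_k\|\g\phi_k\|^2$. By Lemma~\ref{le:lt},
\[
\Big|\sum_k\int_\cO(Dz\,\phi_k)\cdot\phi_k\,dx\Big|\le\frac{\|Dz\|\,\|\rho\|}{\sqrt2}
\le\hf\|\g z\|\sqrt{k_2W}\le\frac\nu2W+\frac{k_2}{8\nu}\|\g z\|^2 .
\]
Since $W\ge2\pi m^2/|\cO|$, it follows that
\[
\sum_{k=1}^m\big[\ka-a_z(t;\phi_k)\big]\le\ka m-\frac{\pi\nu m^2}{|\cO|}
+\frac{k_2}{8\nu}\|\g z\|^2\le\frac{\ka^2|\cO|}{4\pi\nu}+\frac{k_2}{8\nu}\|\g z(t)\|^2 .
\]
From \eqref{diss} and $\la_1\ge2\pi/|\cO|$ we have, uniformly in $z\in\sD$,
\[
\frac1T\int_0^T\|\g z(t)\|^2dt\le\frac{|\cO|\,\|f\|^2}{2\pi\nu^2}+\frac CT .
\]
Therefore Corollary~\ref{co:dim} gives
\[
\dim_f\Ac\le\frac{\ka|\cO|}{4\pi\nu}+\frac{k_2|\cO|\,\|f\|^2}{16\pi\nu^3\ka}
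\quad\mbox{for every}~\ka>0 .
\]
The infimum over $\ka$ equals $\sqrt{k_2}\,G/(4\pi)$. As $\sqrt{k_2}/(4\pi)<0.043<1/23$,
this proves \eqref{dim-2d}.

\subsection{Proof of Theorem~\ref{th:incl}}\label{sect:incl}
We first recall how the semigroup is constructed. The operator $A+C_A+1+M$ from $V$ to $V'$
is the sum of a maximal monotone operator and a bounded linear strongly monotone one.
Hence it is surjective \cite[Chap.~2]{Barbu}. It follows that the part of $A+C_A+M$ in $H$
is maximal monotone in $H$. Let $X_0\subset V$ be its domain. By \cite[Chap.~III]{Brezis},
for $u(0)\in X_0$ problem \eqref{incl} has a unique solution which is locally Lipschitz in
$H$ and takes values in $X_0$. The solution operators extend by continuity to a continuous
semigroup $S_t$ on the closure of $X_0$ in $H$.

If $w$ is the difference of two solutions starting in $X_0$, then the monotonicity of $M$
gives
\begin{equation}\label{dif-incl}
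\|w(t)\|^2+2\int_s^t\langle Aw,w\rangle\,d\tau\le\|w(s)\|^2,\qquad0\le s\le t .
\end{equation}
By \eqref{garding} and Gronwall's lemma,
\begin{equation}\label{lip-incl}
\|w(t)\|^2+2c\int_s^t\|w\|_V^2\,d\tau\le e^{2C_A(t-s)}\|w(s)\|^2,
\end{equation}
where we assume without loss of generality that $C_A\ge0$. Both inequalities extend to all
pairs of trajectories. Indeed, the approximating differences converge uniformly in $H$ and
weakly in $L_2(s,t;V)$, and the functional
$\int_s^t(\langle Aw,w\rangle+C_A\|w\|^2)\,d\tau$ is weakly lower semicontinuous on
$L_2(s,t;V)$.

By \eqref{lip-incl} and Lemma~\ref{le:comp} the operator $S_1$ maps bounded sets into
precompact ones. So bounded invariant sets are precompact, and a bounded absorbing set yields
a compact global attractor.

Let $\Ac$ be a bounded invariant set and let $\sD$ be its closure. By \eqref{dif-incl},
condition {\bf(H1)} holds with $a_z(t;\phi)=\langle A\phi,\phi\rangle$ and $h=0$. The choice
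of $n$ implies that $\ka:=\al_{n+1}>0$. By Ky Fan's variational principle every orthonormal
family $\phi_1,\ldots,\phi_m\in V$ satisfies
\[
\sum_{k=1}^m\big[\ka-\langle A\phi_k,\phi_k\rangle\big]\le\sum_{k=1}^m(\ka-\al_k)
\le\sum_{k=1}^n(\ka-\al_k)=n\ka+|\al_1+\ldots+\al_n| .
\]
Thus {\bf(H2)} holds with any $\Lambda$ greater than the right-hand side, and
Corollary~\ref{co:dim} gives \eqref{ky}.

The equation entered this argument only through \eqref{dif-incl}. So the bound \eqref{ky}
is valid for any other notion of solution which defines a continuous semigroup and for which
this inequality holds.

\appendix
\section{Appendix: weak solutions}
The references \cite{DL,Lions,BGMS} treat particular laws or other boundary conditions.
We therefore recall the proof of Proposition~\ref{pr:wp} under hypothesis {\bf(G)}.

\emph{Estimates and uniqueness.}
A function $u\in L_\infty(0,T;H)\cap L_p(0,T;V_p)$ belongs to $L_{pb'}(\cO_T)$. Since
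$p\ge1+2d/(d+2)$, we have $pb'\ge2p'$, and so $u\otimes u\in L_{p'}(\cO_T)$. Thus every term
of \eqref{fl.1} lies in $L_{p'}(0,T;V_p')$, and solutions are admissible test functions.
This gives \eqref{energy}, and then \eqref{apriori} follows from {\bf(G)}. Testing the
equation for $w=u-v$ with $w$ and using the monotonicity of $\cG$, we get \eqref{dif}.
By \eqref{gn} and Young's inequality,
\[
\int_\cO|Du|\,|w|^2dx\le C\|Du\|_{L_b}\|w\|^{2/b}\|\g w\|^{2/b'}
\le\frac\nu2\|\g w\|^2+C\|Du\|_{L_b}^b\|w\|^2 .
\]
As $b\le p$, Gronwall's lemma gives \eqref{lip} and uniqueness.

\emph{Existence.}
Let $\cG^0(D)$ be the element of least norm in $\cG(D)$. Let $\cG_m$ be the convolution of
$\cG^0$ with a smooth probability density supported in the ball of radius $1/m$. The maps
$\cG_m$ satisfy the two inequalities in {\bf(G)} with constants independent of $m$. Moreover,
the monotonicity of $\cG$ implies that for $\chi\in\cG(E)$
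\begin{equation}\label{almost}
(\cG_m(D)-\chi):(D-E)\ge-\frac Cm\big(1+|D|^{p-1}+|\chi|\big).
\end{equation}
Let $Y$ be the closure of the solenoidal test fields in $H^3(\cO)$. Take a basis which is
orthogonal both in $H$ and in $Y$, and let $u_m$ be the $m$-th Galerkin approximation for the
law $\cG_m$. The energy identity bounds $u_m$ in $L_\infty(0,T;H)\cap L_p(0,T;V_p)$. Hence
$\sigma_m=\cG_m(Du_m)$ is bounded in $L_{p'}(\cO_T)$ and $\pd_tu_m$ is bounded in
$L_{p'}(0,T;Y')$. Along a subsequence $u_m$ and $\sigma_m$ converge weakly to some $u$ and
$\sigma$, and $u_m\to u$ in $L_2(0,T;H)$ by the Aubin--Lions lemma. The pair $(u,\sigma)$
satisfies \eqref{fl.1}. So $u_t\in L_{p'}(0,T;V_p')$, $u\in C([0,T];H)$, and \eqref{energy}
holds. Also $u(0)=u_0$ and $u_m(T)\to u(T)$ weakly in $H$. Comparing the energy identities
for $u_m$ and $u$, we find
\[
\limsup_{m\to\infty}\int_{\cO_T}\sigma_m:Du_m\le\int_{\cO_T}\sigma:Du .
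\]
Together with \eqref{almost} this shows that $\int_{\cO_T}(\sigma-\chi):(Du-E)\ge0$ for all
$E\in L_p(\cO_T)$ and $\chi\in L_{p'}(\cO_T)$ such that $\chi\in\cG(E)$ almost everywhere.

Put $J(E)=|E|^{p-2}E$. The graph $\cG+J$ is maximal monotone, strictly monotone and coercive,
so its inverse is a continuous map defined everywhere. We can therefore choose measurable $E$
and $\chi\in\cG(E)$ with $\chi+J(E)=\sigma+J(Du)$. Since $\chi:E\ge0$, we have
$|E|^{p-1}\le|\sigma+J(Du)|$, and this pair is admissible. For it the last inequality reads
$\int_{\cO_T}(J(Du)-J(E)):(Du-E)\le0$. Hence $E=Du$ and $\sigma=\chi\in\cG(Du)$.

\end{document}
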